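\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Schr\"odinger controllability on lattice surfaces]
{Controllability of the Schr\"odinger equation on lattice surfaces and polygons:
a necessary and sufficient geometric condition}
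\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the open sets from which the Schr\"odinger equation is exactly
controllable on any lattice (Veech) translation surface of genus at least two.
They are those which meet each member of an explicit collection of unions of
periodic cylinders, and controllability then holds in arbitrarily short time.
In a regular polygon with five or at least seven sides, and in the L-shaped
membrane, the condition is that the control region meets every maximal band of
periodic billiard trajectories. Sufficiency rests on a resolvent estimate which
bounds traces on saddle connections uniformly in the frequency. Necessity is
proved by transmuting high frequency solutions into solutions of a paraxial
equation with a free real parameter.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $S$ be a compact connected translation surface of genus at least two.
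Outside a finite set $\Sigma$, it has coordinates $(x,y)$ defined up to
translations. Each point of $\Sigma$ is a cone point of angle $2\pi m$ for some
integer $m\geq2$. Let $\norm{\cdot}$ denote the norm of $L^2(S)$ and let $H^1(S)$
be the space of $L^2$ functions whose gradient on $S\setminus\Sigma$ is in $L^2$.
Since points have zero capacity, $C_c^\infty(S\setminus\Sigma)$ is dense in
$H^1(S)$. Let $A=-\Delta$ be the self-adjoint operator defined by the form
$\norm{\nabla u}^2$ on $H^1(S)$. Its resolvent is compact.

A nonempty open set $\omega\subset S$ defines the control system
\begin{equation}\label{eq:syst}
\dot\phi(t)-iA\phi(t)=\one_\omega f(t),\qquad
\phi(0)\in L^2(S),\quad f\in L^2((0,T)\times S).
\end{equation}
We also consider this system when $A$ is the Dirichlet Laplacian of a plane
polygon.

\begin{defn}
The system \eqref{eq:syst} is \emph{exactly controllable in time $T$} when any
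initial state can be steered to any final state $\phi(T)$ by some input $f$.
By duality (cf.~\cite{DR}), this amounts to the existence of $K_T$ such that
\begin{equation}\label{eq:obs}
\forall u\in L^2,\qquad
\norm{u}^2\leq K_T\int_0^T\norm{\one_\omega e^{itA}u}^2\,dt .
\end{equation}
\end{defn}

By theorem~5.1 of Miller's article \cite{Mil}, \eqref{eq:obs} holds for some $T$
if and only if
\begin{equation}\label{eq:res}
\exists M>0,\ \forall\tau\in\R,\ \forall u\in D(A),\qquad
\norm{u}^2\leq M\norm{(A-\tau)u}^2+M\norm{\one_\omega u}^2 .
\end{equation}
The basic question is what this condition says about the geometry of $\omega$.
On smooth compact manifolds it is enough that every ray of geometric optics meets
$\omega$ (cf.~\cite{Leb,Mil}), but this is not necessary in general. Complete
answers are rare. They are known for flat tori \cite{Jaf}, the disk \cite{ALM}
and negatively curved surfaces \cite{DJN}.

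This paper answers the question for all lattice surfaces, a class which contains
the square-tiled surfaces and the unfoldings of the regular polygons. The
geometric condition is defined in section~\ref{sec:geom} and the results are
stated in section~\ref{sec:results}. The difficulty comes from diffraction. A wave
of frequency $k$ travels a distance of order $k$ in unit time. If it follows a
periodic direction, it grazes the cone points about $k$ times, and their cumulated
effect is of order one. Depending on an arithmetic condition, the boundary of a
periodic cylinder either lets the wave through or confines it.

The first tool is an \emph{admissibility resolvent estimate} for traces on saddle
connections. It is proved in section~\ref{sec:res}, using a lemma on periods from
section~\ref{sec:per}. The sufficiency of the geometric condition is deduced in
section~\ref{sec:suff}. The second tool is a \emph{transmutation} of solutions at
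infinite frequency into solutions of a paraxial equation on $S$. It replaces the
frequency, which is restricted to an arithmetic progression, by a continuous
parameter over which one can average. The paraxial operator is studied in
section~\ref{sec:par}, and the transmutation proves necessity in
section~\ref{sec:trans}. Polygons are treated in section~\ref{sec:poly}.

We write $D_x=-i\partial_x$ and $\jb{s}=(1+|s|^2)^{1/2}$. The notation
$a\lesssim b$ means $a\leq Kb$, where $K$ does not depend on the functions and
frequencies involved, and $a\asymp b$ means $a\lesssim b\lesssim a$.

\section{Cylinders, leaves and traps}\label{sec:geom}

A \emph{saddle connection} is a straight segment with endpoints in $\Sigma$ and no
point of $\Sigma$ inside. Its \emph{holonomy} is the vector $(\int dx,\int dy)$.
A \emph{cylinder} is a maximal open annulus filled with parallel closed geodesics.
A direction is \emph{periodic} when $S$ is the union of finitely many cylinders and
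saddle connections in this direction. There are countably many such directions.

From now on $S$ is a \emph{lattice surface}: the derivatives of its orientation
preserving affine automorphisms form a lattice in $SL_2(\R)$. This property is
preserved by linear changes of the coordinates $(x,y)$. We use three known
consequences.
\begin{itemize}
\item[(V1)] (Veech \cite{V89}.) The direction of any saddle connection is
periodic, and the ratios of height to circumference of its cylinders are
commensurable. In any other direction, every infinite half-geodesic is dense.
\item[(V2)] (Vorobets \cite{Vor}, cf.\ theorem~1.3 in \cite{SW}.) There is a $c>0$
such that $|v\wedge v'|\geq c$ for all non-parallel holonomies $v$, $v'$ of saddle
connections.
\item[(V3)] (M\"oller \cite{Mol}, proposition~2.4.) The smallest subspace $W$ of
$H^1(S;\R)$ which is defined over $\Q$ and contains $[dx]$ and $[dy]$ is a Hodge
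substructure, i.e.\ the Hodge star $*$ preserves the harmonic forms whose class is
in $W$.
\end{itemize}

When studying a periodic direction, we rotate the coordinates to make it
horizontal. Each horizontal cylinder is then
$C=(\R/\ell_C\Z)_x\times(0,w_C)_y$. Its two boundary circles, the bottom and the
top, are called its \emph{ends}. The horizontal saddle connections are the edges of
a finite graph $G$ with vertex set $\Sigma$. Each edge occurs exactly once among
the bottoms and exactly once among the tops. Two half-edges which are adjacent
around a vertex are consecutive in some end. Hence a function on the edges which is
continuous along every end is continuous on $G$.

The connected components $L$ of $G$ are called \emph{leaves}. For
$h<\min w_C/2$, let $L_h$ be the union of $L$ and of the collars of height $h$ of
the ends lying on $L$. This neighborhood retracts onto $L$. The union of the $L_h$
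is denoted by $G_h$. The group of \emph{periods} of $L$ is
\[
\Per(L)=\Big\{\int_\gamma dx\ \Big|\ \gamma\text{ is a closed path in }L\Big\}.
\]
It contains $\ell_C$ whenever $C$ has an end on $L$.

\begin{defn}\label{def:trap}
An end of $C$ lying on the leaf $L$ is \emph{transparent} if $\Per(L)=\ell_C\Z$,
and \emph{opaque} otherwise. A \emph{trap} is a nonempty family of parallel
cylinders of equal circumference such that each transparent end of a member lies on
the same leaf as some other end of a member (possibly of the same member).
A set \emph{meets} a trap if it meets at least one of its members.
\end{defn}

Thus a single cylinder is a trap exactly when its two ends are opaque or lie on
the same leaf.

A \emph{mode} is a pair $j=(C,\xi_j)$ where $C$ is a horizontal cylinder and
$\xi_j\in2\pi\Z/\ell_C$. We set $w_j=w_C$, and $e_j=\ell_C^{-1/2}e^{i\xi_jx}$ on
$C$, $e_j=0$ elsewhere. Any $u\in L^2(S)$ has an orthogonal expansion
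$u=\sum_ju_j(y)e_j$ with $u_j\in L^2(0,w_j)$. The number of modes with $\xi_j$ in a
unit interval is bounded.

\section{Main results}\label{sec:results}

\begin{thm}\label{th:main}
Let $\omega$ be a nonempty open subset of a lattice surface $S$ of genus at least
two. The following are equivalent:
\begin{itemize}
\item[i)] the system \eqref{eq:syst} is exactly controllable in some time;
\item[ii)] it is exactly controllable in every time $T>0$;
\item[iii)] the resolvent estimate \eqref{eq:res} holds;
\item[iv)] $\omega$ meets every trap, in every periodic direction.
\end{itemize}
\end{thm}

\begin{rem}
The arithmetic in definition~\ref{def:trap} cannot be avoided. Consider a
square-tiled surface of genus two made of a cylinder of circumference
$\ell_1+\ell_2$ whose top is joined to its bottom by two cylinders $C_1$, $C_2$ of
circumferences $\ell_1$, $\ell_2$. Each of the two leaves is a figure eight with
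period group $\ell_1\Z+\ell_2\Z$. By theorem~\ref{th:main}, the system is
controllable from $S\setminus\overline{C_1}$ if and only if $\ell_1$ divides
$\ell_2$. The combinatorial part of the definition is akin to the condition for
controlling waves on metric graphs in \cite{ADJL}.
\end{rem}

A polygon $P$ with angles in $\pi\Q$ unfolds into a translation surface.
A \emph{band} of $P$ is the image in $P$ of a cylinder of this surface, i.e.\ the
region swept by a maximal family of parallel periodic billiard trajectories.

\begin{thm}\label{th:poly}
Let $P$ be a regular polygon with $n=5$ or $n\geq7$ sides, or a polygon whose
unfolding is a lattice surface with exactly one cone point (e.g.\ the L-shaped
union of three equal squares). Let $\omega\subset P$ be open. If $\omega$ meets
every band, then the Schr\"odinger equation in $P$ with the Dirichlet condition is
exactly controllable from $\omega$ in every time $T>0$. Otherwise it is exactly
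controllable in no time.
\end{thm}

\begin{rem}
In a rectangle any nonempty open set is a control region (cf.~\cite{Jaf}), and the
same holds in the equilateral triangle, which also unfolds into a torus (cf.\
\cite{AL} for rough control regions). For polygons with diffractive corners, the
earlier results known to us assume that $\omega$ contains a neighborhood of all the
vertices or of the complement of a rectangular part. They are due to Burq and
Zworski \cite{BZ04,BZ05} for partially rectangular domains, to Hassell, Hillairet
and Marzuola \cite{HHM} and Ceki\'c, Georgiev and Mukherjee \cite{CGM} for
eigenfunctions, and to Qu and Duan \cite{QD} for the Schr\"odinger equation in
convex polyhedra in large time. In theorem~\ref{th:poly}, $\omega$ may stay away
from the vertices, and it only has to meet one trajectory in each band.
\end{rem}

\begin{rem}
In the regular $n$-gon inscribed in the unit circle, the band of the trajectory
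joining the midpoints of consecutive sides lies in the triangles spanned by three
consecutive vertices. Hence, for $n=5$ and $n\geq7$, the concentric disk of radius
$\cos(2\pi/n)$ is not a control region.
\end{rem}

The sufficiency of iv) relies on the following estimate. It implies that the trace
on $G$ is an admissible observation operator for $e^{itA}$ on $L^2(S)$.

\begin{thm}\label{th:adm}
Assume that the horizontal direction is periodic. There is a $K>0$ such that
\[
\forall\tau\in\R,\ \forall u\in D(A),\qquad
\sum_j\sup_y|u_j(y)|^2\leq K\big(\norm{u}^2+\norm{(A-\tau)u}^2\big).
\]
\end{thm}

In particular, normalized eigenfunctions are bounded in $L^2$ on each saddle
connection. For a geodesic on a general smooth surface, the sharp bound grows like
$\tau^{1/8}$ (cf.~\cite{BGT}).

The necessity of iv) follows from:

\begin{thm}\label{th:trapped}
Let $\mathcal T$ be a horizontal trap of circumference $\ell$. There are $\eta>0$,
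numbers $c_C\in\{0,\pm1\}$ not all zero, a choice of the origin of $x$ in each
cylinder, and a sequence of $k\to+\infty$ in $2\pi\Z/\ell$ along which
\begin{equation}\label{eq:phik}
\phi_k=\sum_{C\in\mathcal T}c_C\sin(\eta y)\,e_{(C,k)}
\end{equation}
satisfies
$\sup_{0\leq t\leq T}\norm{e^{itA}\phi_k-e^{it(k^2+\eta^2)}\phi_k}\to0$
for every $T>0$.
\end{thm}

\begin{rem}
Bogomolny and Schmit argued on physical grounds that repeated diffraction acts as a
Dirichlet condition on the boundary of a band, which leads to states like
\eqref{eq:phik} (cf.~\cite{BS,Bog}). Friedland and Uebersch\"ar \cite{FU}
constructed quasimodes localized in direction on translation surfaces, with spectral
width $O(\tau^{3/8+\eps})$ at energy $\tau$. Disproving \eqref{eq:res} requires a
width which tends to zero.
\end{rem}

\begin{rem}
By lemma~7.1 in \cite{Mil}, theorems~\ref{th:main} and~\ref{th:poly} also
characterize the control regions of the form $\omega\times\tilde M$ in products
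with a compact manifold $\tilde M$, such as prisms. Our proofs argue by
contradiction and give no bound on $K_T$ as $T\to0$. They leave open the case of
surfaces without the lattice property. For the lattice polygons not covered by
section~\ref{sec:poly}, such as the regular hexagon, we obtain the sufficiency of
iv) on the unfolding but do not claim its necessity.
\end{rem}

\section{The periods of a leaf}\label{sec:per}

In this section and the next one, the horizontal direction is periodic.

\begin{lem}\label{lem:per}
The periods of a leaf $L$ are rational linear combinations of the circumferences of
the cylinders which have an end on $L$.
\end{lem}

\begin{proof}
Let $\mathcal V\subset\R$ be the $\Q$-span of the periods of all the leaves. We
view cohomology classes as homomorphisms from $H_1(S;\Z)$ to $\R$. The space $W$ in
(V3) is the annihilator of the cycles on which $dx$ and $dy$ both vanish. Hence it
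contains the space $W_y$ of the classes $\varphi\circ[dy]$, where
$\varphi:\R\to\R$ is $\Q$-linear. These classes vanish on the cycles of $G$. The
dimension of $W_y$ is the rank of the group of periods of $dy$. Some affine
automorphism $F$ does not preserve the horizontal direction, so that
$\int_{F\gamma}dy=c\int_\gamma dx$ with $c\neq0$ for all cycles $\gamma$ of $G$.
Therefore $\dim_\R W_y\geq\dim_\Q\mathcal V$.

Let $S_t$ be the surface $S$ stretched vertically by the factor $t\geq1$, and
represent $\beta\in W_y$ by a harmonic form on $S_t$. By (V3), $[*\beta]\in W$.
Hence there is a $\Q$-linear map $\varphi_\beta:\mathcal V\to\R$ such that
$\int_\gamma*\beta=\varphi_\beta(\int_\gamma dx)$ for all cycles $\gamma$ of $G$.
A closed form with no periods on $G$ is cohomologous to a sum of forms
$\chi_C(y)\,dy$ supported in the cylinders. The wedge product of two such forms
therefore has zero integral. In particular $\varphi_\beta=0$ implies
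$\int\beta\wedge*\beta=0$. Thus $\beta\mapsto\varphi_\beta$ is injective, hence
onto $\operatorname{Hom}_\Q(\mathcal V,\R)$.

Let $\varphi\in\operatorname{Hom}_\Q(\mathcal V,\R)$ vanish on the circumferences
of the cylinders with an end on $L$. We must show that it vanishes on $\Per(L)$.
Let $\beta_t$ be the harmonic form on $S_t$ with $\varphi_{\beta_t}=\varphi$. Fix a
closed form $\alpha$ cohomologous to $*\beta_1$ and vanishing near $\Sigma$. Then
$\int\beta_t\wedge*\beta_t=\int\beta_t\wedge\alpha$, so that
$\norm{\beta_t}_{L^2(S_t)}^2\leq\norm{\alpha}_{L^2(S_t)}^2=O(t)$.

For $h<t\min w_C/2$, we have $\beta_t=dU$ on $L_h\subset S_t$ with $U$ harmonic.
By the choice of $\varphi$, the normal derivative of $U$ has mean zero on each
boundary circle of $L_h$. By Green's formula and Wirtinger's inequality,
$E(h)=\int_{L_h}|\nabla U|^2$ satisfies $E(h)\lesssim E'(h)$. Hence
$E(1)=O(te^{-ct})$ with $c>0$. The Riemann surface $L_1$ does not depend on large
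$t$. For any cycle $\gamma$ of $L$, interior estimates now give
$|\varphi(\int_\gamma dx)|=|\int_\gamma*dU|\lesssim E(1)^{1/2}\to0$.
\end{proof}

\section{Admissibility resolvent estimate}\label{sec:res}

This section proves theorem~\ref{th:adm}. When $\tau$ is bounded from above, the
right hand side controls the $H^1$ norm of $u$ and the estimate is clear. We may
therefore take $\tau=k^2$ with $k$ large and, by density, assume that $u$ is a
finite sum of eigenfunctions. Such a function is smooth in the coordinate
$(x+iy)^{1/m}$ near a cone point of angle $2\pi m$. Hence it is continuous, and its
gradient is $O(r^{1/m-1})$ at distance $r$ from this point.

Let $g$ and $h$ be the traces of $u$ and $\partial_yu$ on $G$. On each end,
$g\in W^{1,p}$ and $h\in L^p$ for some $p>1$, so the Fourier series of $g$
converges absolutely. The Fourier coefficients of $g$ and $h$ on the bottoms and on
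the tops are
\[
g_j^+=u_j(0),\quad h_j^+=u_j'(0),\qquad g_j^-=u_j(w_j),\quad h_j^-=u_j'(w_j).
\]
With $f=(A-k^2)u$, we have $-u_j''+(\xi_j^2-k^2)u_j=f_j$. We set $s_j=\xi_j-k$ and
\[
N_j=\norm{u_j}_{L^2}+\norm{f_j}_{L^2},\quad b_j=|g_j^+|+|g_j^-|+N_j,\quad
N^2=\sum_jN_j^2,\quad B^2=\sum_jb_j^2 .
\]
The mode $j$ is \emph{evanescent} if $\xi_j^2-k^2>1$, and then
$\lambda_j=(\xi_j^2-k^2)^{1/2}$.

\begin{lem}\label{lem:modes}
The following estimates hold:
\begin{align}
&\sup|u_j|\lesssim b_j,\quad |h_j^\pm|\lesssim\jb{\xi_j^2-k^2}^{1/2}b_j
 \lesssim\sqrt k\,\jb{s_j}b_j &&\text{for all } j,\label{eq:m1}\\
&b_j\lesssim N_j &&\text{if $j$ is not evanescent},\label{eq:m2}\\
&h_j^\pm=\mp\lambda_jg_j^\pm+O(N_j) &&\text{if $j$ is evanescent},\label{eq:m3}
\end{align}
\begin{equation}\label{eq:flux}
\sum_{j\text{ evanescent}}\lambda_j\big(|g_j^+|^2+|g_j^-|^2\big)\lesssim kN^2 .
\end{equation}
\end{lem}

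\begin{proof}
If $j$ is not evanescent, the variation of constants formula gives
$\sup|u_j|+\jb{\xi_j^2-k^2}^{-1/2}\sup|u_j'|\lesssim N_j$. If $j$ is evanescent,
the maximum principle gives $\sup|u_j|\lesssim b_j$. In this case, integrate the
equation against $\theta(y)e^{-\lambda_jy}$, where $\theta=1$ near $0$ and
$\theta=0$ near $w_j$. This gives \eqref{eq:m3} at the bottom, and the top is
symmetric. The estimates \eqref{eq:m1} follow. Finally, \eqref{eq:flux} is obtained
by inserting \eqref{eq:m1}--\eqref{eq:m3} in the identity
$\sum_jh_j^+\overline{g_j^+}=\int_Gh\bar g=\sum_jh_j^-\overline{g_j^-}$.
\end{proof}

By \eqref{eq:m1}, the theorem amounts to $B\lesssim N$. We first prove this up to a
remainder carried by the modes close to the thresholds $\pm k$.

\begin{lem}\label{lem:garding}
For large $k$, $B\lesssim N+Y$, where $Y^2=\sum_j\jb{|\xi_j|-k}^{-1/2}b_j^2$.
\end{lem}

\begin{proof}
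Set $Z^2=N^2+Y^2+k^{-1/2}B^2$, and note that $|s_j|\geq\big||\xi_j|-k\big|$.

Let $D_+$ and $D_-$ be the operator $D_x$ on the disjoint union of the bottom
circles and of the top circles respectively. Both act on functions on $G$. Let
$\lambda(z)$ be the square root of $z^2-k^2$ with positive real part, for
$\Re z>0$ and $z\notin(0,k]$. We define
\[
\Phi_\pm(z)=\lambda(z)^{-1}(D_\pm-z)^{-1}\big(h+\lambda(z)g\big),\qquad
\norm{\Phi_\pm(z)}_{L^2(G)}^2
=\sum_j\frac{|h_j^\pm+\lambda(z)g_j^\pm|^2}{|\lambda(z)|^2|\xi_j-z|^2}.
\]
The function $\Phi_+(z)$ is continuous along the bottoms, and $\Phi_-(z)$ is
continuous along the tops. Let $J(z)$ be the finite vector of the jumps of
$\Phi_+(z)$ between consecutive edges of the \emph{tops}. It is meromorphic in $z$
with simple poles at the $\xi_j$. It is also the vector of jumps of
$\Phi_+-\Phi_-$, which is a multiple of $e^{izx}$ on each edge. With
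$Q=\norm{\Phi_+}_{L^2}^2+\norm{\Phi_-}_{L^2}^2$, it follows that
\begin{equation}\label{eq:J}
|J(z)|^2\lesssim\jb{\Im z}\,Q(z),\qquad
\norm{\Phi_-(z)}_{L^2}\lesssim\norm{\Phi_+(z)}_{L^2}+|J(z)|\quad\text{if }\Im z=1.
\end{equation}
The second inequality holds because the kernel of $(D_--z)^{-1}$ is uniformly
bounded for $\Im z=1$.

Choose $a_1\in[k/2,k/2+1]$, $a_2\in[k+1,k+2]$ and $a_3\in[3k/2,3k/2+1]$ at a
distance $\gtrsim1$ from all the $\xi_j$. Let
\[
\mathcal D=\{a_1<\Re z<a_3,\ |\Im z|<k/2\}\setminus\{\Re z\leq a_2,\ |\Im z|\leq1\},
\]
and let $\Gamma$ be the part of $\partial\mathcal D$ which borders the removed
half-strip. For $0<\eps\leq1/4$ and $k\geq1/\eps$, let $\mathcal E$ be the set of
the $O(\eps k)$ modes with $3\leq s_j\leq\eps k$, and set $z_j=\xi_j+i$ for
$j\in\mathcal E$. The implied constants below do not depend on $\eps$.

On $\partial\mathcal D$ and at the points $z_j$, we have
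$|\lambda(z)|^2\asymp k|z-k|$ and, for every mode $l$,
$\jb{\xi_l^2-k^2}\lesssim k|z-k|+k|\xi_l-z|+|\xi_l-z|^2$. By \eqref{eq:m1}, the
contribution of $l$ to $Q(z)$ is therefore $O(b_l^2q_l(z))$, where
\[
q_l(z)=\frac1{|\xi_l-z|^2}+\frac1{|z-k|\,|\xi_l-z|}+\frac1{k|z-k|}.
\]
The integral of $q_l$ over $\Gamma$ is $O(1)$, and it is
$O(\jb{s_l}^{-1/2}+k^{-1/2})$ if $\xi_l\notin[0,k+3]$. Using \eqref{eq:m2} for
$\xi_l\in[0,k]$, we get $\int_\Gamma|J|^2|dz|\lesssim Z^2$. On the rest of
$\partial\mathcal D$ we have $q_l\lesssim\jb{\Im z}^{-2}$, hence
$|J|\lesssim B\jb{\Im z}^{-1/2}$, and $|z-z_j|\gtrsim k$. By \eqref{eq:m3}, a mode
$l$ with $\xi_l\in\mathcal D$ contributes $O(N_lk^{-1/2})$ to the residue of $J$.
Cauchy's formula in $\mathcal D$ now yields
\[
|J(z_j)|\lesssim\int_\Gamma\frac{|J(z)|\,|dz|}{s_j+|z-k|}+k^{-1/2}B,
\qquad j\in\mathcal E .
\]
By Hilbert's inequality (the kernel $1/(s+s')$ is bounded on $L^2(0,\infty)$),
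\begin{equation}\label{eq:sumJ}
\sum_{j\in\mathcal E}|J(z_j)|^2\lesssim Z^2+\eps B^2 .
\end{equation}

Next we claim that, for $j\in\mathcal E$,
\begin{equation}\label{eq:Phi+}
\norm{\Phi_+(z_j)}_{L^2}^2\lesssim
\sum_lb_l^2\Big(\frac1{s_j(s_j+|s_l|)}+\frac1{ks_j}\Big)
+\sum_l\frac{N_l^2}{|\xi_l-z_j|^2}.
\end{equation}
For the modes with $s_l\leq1$, this follows from the bound $b_l^2q_l(z_j)$. For the
other modes, \eqref{eq:m3} gives
$h_l^++\lambda(z_j)g_l^+=(\lambda(z_j)-\lambda_l)g_l^++O(N_l)$, and
\[
\Big|\frac{\lambda(z_j)-\lambda_l}{z_j-\xi_l}\Big|^2
=\Big|\frac{z_j+\xi_l}{\lambda(z_j)+\lambda_l}\Big|^2
\lesssim\frac{k^2+s_l^2}{k(s_j+s_l)+s_l^2}\leq\frac k{s_j+s_l}+1 .
\]
Dividing by $|\lambda(z_j)|^2\asymp ks_j$ proves \eqref{eq:Phi+}. The sum of its
right hand side over $j\in\mathcal E$ is $O(Z^2)$.

On the tops, the sign in \eqref{eq:m3} is the opposite one. Keeping only the mode
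$j$ in $\Phi_-(z_j)$, we get $|g_j^-|\lesssim\norm{\Phi_-(z_j)}_{L^2}+N_j$. With
\eqref{eq:J}, \eqref{eq:sumJ} and \eqref{eq:Phi+}, this gives
$\sum_{j\in\mathcal E}|g_j^-|^2\lesssim Z^2+\eps B^2$. Reversing the $y$ axis gives
the same bound for $g_j^+$, and reversing the $x$ axis gives it for the modes near
$-k$. By \eqref{eq:flux}, the modes with $|\xi_j|>(1+\eps)k$ contribute
$O(\eps^{-1/2}N^2)$ to $B^2$. Those with $|\xi_j|<k+3$ contribute $O(N^2+Y^2)$.
Altogether,
\[
B^2\lesssim\eps^{-1/2}N^2+Y^2+(\eps+k^{-1/2})B^2 .
\]
The lemma follows by fixing $\eps$ small enough.
\end{proof}

\begin{proof}[Proof of theorem~\ref{th:adm}]
Assume that $B=1$ and $N\to0$ along a sequence with $k\to\infty$. By
lemma~\ref{lem:garding}, $Y\gtrsim1$. After extraction and possibly complex
conjugation, there is a mode with $s_j$ bounded and $|g_j^+|+|g_j^-|\gtrsim1$. In
each cylinder the $s_j$ form an arithmetic progression. We label the modes and
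extract a subsequence so that each $s_j$ and each $|g_j^\pm|$ converges. A mode is
called \emph{principal} if $s_j\to0$. There is at most one in each cylinder.

Let $e$ be an edge, with $x$ measured from its origin. By lemma~\ref{lem:modes} and
after a further extraction, the following limits hold in $\mathcal D'(e)$ for both
signs:
\[
e^{-ikx}g\to\sum_{s\geq0}\alpha_s^\pm e^{isx},\qquad
(2k)^{-1/2}e^{-ikx}h\to\mp\sum_{s\geq0}\sqrt s\,\alpha_s^\pm e^{isx}.
\]
Here $s$ runs over the limits of the $s_j$ in the cylinder $C$ lying above $e$ for
the sign $+$ and below $e$ for the sign $-$, and
$|\alpha_s^\pm|=\ell_C^{-1/2}\lim|g_j^\pm|$. Negative $s$ do not occur because of
\eqref{eq:m2}. These series are boundary values of holomorphic functions in the
upper half-plane. Two of them which agree on an interval agree everywhere, and so
have the same coefficients. Thus $\alpha_s^+=\alpha_s^-$ and
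$\sqrt s\,\alpha_s^+=-\sqrt s\,\alpha_s^-$. Only the coefficient
$\alpha_e=\alpha_0^\pm$ can be nonzero, and it is nonzero for some edge. Let $L$ be
the leaf of this edge.

Define $\tilde g=\alpha_ee^{ikx}$ on each edge $e$ of $L$. On each end, $\tilde g$
differs uniformly by $o(1)$ from the principal term $g_j^\pm e_j$ (taken to be zero
if there is no principal mode), which is continuous along this end. Hence the jumps
of $\tilde g$ at the vertices tend to zero. It follows that $|\alpha_e|$ is a
constant $\alpha>0$ on $L$, and that $e^{ikp}\to1$ for all $p\in\Per(L)$. Moreover,
every end on $L$ has a principal mode, and this mode is evanescent by
\eqref{eq:m2}. Let $\delta$ be the largest $s_j$ among these principal modes. Then
\[
\delta\to0,\qquad \max\lambda_j\asymp\sqrt{k\delta}\gtrsim1 .
\]

Each cylinder $C$ with an end on $L$ satisfies
$\dist(k\ell_C,2\pi\Z)\lesssim\delta$. By lemma~\ref{lem:per}, for each
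$p\in\Per(L)$ there is an integer $q\geq1$ such that $e^{ikqp}=1+O(\delta)$. Since
$e^{ikp}\to1$, this improves to $e^{ikp}=1+O(\delta)$. We can therefore define a
continuous function $\psi$ of modulus one on $L$ which is a multiple of $e^{ik_ex}$
on each edge, with $k_e=k$ on a spanning tree and $k_e=k+O(\delta)$ on the other
edges. We normalize its phase so that $\tilde g=\alpha\psi+o(1)$ uniformly.

Let $\psi_j^\pm$ be the Fourier coefficients of $\psi$ on the ends lying on $L$.
Integrating by parts gives
$s_j\psi_j^\pm=\sum_e(k_e-k)\int_e\psi\bar e_j$. Hence
$|\psi_j^\pm|\lesssim\delta\jb{s_j}^{-2}$ if $j$ is not principal. If $j$ is
principal, then $g_j^\pm\overline{\psi_j^\pm}=\alpha\ell_C+o(1)$. We insert this,
\eqref{eq:m1} and \eqref{eq:m3} in the identity
$\sum h_j^+\overline{\psi_j^+}=\int_Lh\bar\psi=\sum h_j^-\overline{\psi_j^-}$ and
obtain
\[
\sum_{\text{ends on }L}\lambda_j\big(\alpha\ell_C+o(1)\big)=O(N+\sqrt k\,\delta),
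\]
where $j$ is the principal mode of the end. The left hand side has modulus
$\gtrsim\sqrt{k\delta}$, whereas the right hand side is $o(\sqrt{k\delta})$. This
contradiction completes the proof.
\end{proof}

\begin{cor}\label{cor:nonconc}
For every $T>0$ there is a $K$ such that, for all $u\in L^2(S)$ and all small
$h>0$, $\int_0^T\norm{\one_{G_h}e^{itA}u}^2dt\leq Kh\norm{u}^2$.
\end{cor}

\begin{proof}
Theorem~\ref{th:adm} gives
$\norm{\one_{G_h}v}^2\lesssim h(\norm v^2+\norm{(A-\tau)v}^2)$. As in
\cite{BZ04,Mil}, we apply this to the Fourier transform in time of
$\chi(t)e^{itA}u$, where $u\in D(A)$ and $\chi\in C_c^\infty(\R)$ equals $1$ on
$[0,T]$. We then integrate in $\tau$ and use Plancherel's theorem.
\end{proof}

\section{Sufficiency of the geometric condition}\label{sec:suff}

We use microlocal defect measures (cf.~\cite{Ger}, and \cite{DGL} for the
Schr\"odinger equation). Let $\Omega$ be an open interval, an open flat cylinder or
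$S\setminus\Sigma$. Let $(u_n)$ be a sequence of solutions of
$\partial_tu+i\Delta u=0$ which tends weakly to zero in $L^2((0,T)\times\Omega)$.
By the equation, it tends to zero strongly in $L^2(0,T;H^{-1}_{\rm loc})$. After
extraction, there is a finite positive measure $\mu$ on the product of
$(0,T)\times\Omega$ and the sphere of directions such that
$\int\scal{Q(t)u_n}{u_n}dt\to\int q\,d\mu$ for every smooth compactly supported
family $Q(t)$ of classical pseudodifferential operators of order zero on $\Omega$
with principal symbol $q$. The projection of $\mu$ on $(0,T)\times\Omega$ is the
weak limit of $|u_n|^2$. Commuting the equation with operators of order $-1$ shows
that $\mu$ is locally invariant under the straight line flow in $\Omega$ at fixed
$t$. The measure of a sum of $p$ sequences is at most $p$ times the sum of their
measures.

In dimension two, $\mu^{\rm h}$ denotes the restriction of $\mu$ to the two
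horizontal directions. The next lemma is a time dependent version of the separation
of variables argument of Burq and Zworski \cite{BZ04,BZ05}.

\begin{lem}\label{lem:cyl}
Let $\Omega=(\R/\ell\Z)\times I$, where $I$ is an open interval. If $\mu^{\rm h}$
vanishes over $(0,T)\times U$ for some nonempty open set $U\subset\Omega$, then
$\mu^{\rm h}=0$.
\end{lem}

\begin{proof}
By invariance, $\mu^{\rm h}$ vanishes over a strip $\{y\in\overline{I_0}\}$, where
$I_0\Subset I$ is an open interval. Let $I_0\subset I_1\Subset I_2\Subset I$ and
$T_1\Subset T_2\Subset(0,T)$ be open intervals. For each $\delta>0$ there is a
$K_\delta$ such that all solutions of $\partial_tv+i\partial_y^2v=0$ satisfy
\begin{equation}\label{eq:1d}
\norm v_{L^2(T_1\times I_1)}^2\leq\delta\norm v_{L^2(T_2\times I_2)}^2
+K_\delta\norm v_{L^2(T_2\times I_0)}^2 .
\end{equation}
Indeed, consider a sequence of solutions which is bounded in $L^2(T_2\times I_2)$
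and tends to zero on $T_2\times I_0$. It tends weakly to zero by Holmgren's
theorem. Its defect measures are invariant under translations in $y$, so they
vanish, and the sequence tends to zero on $T_1\times I_1$.

Let $\rho\in C_c^\infty(\R)$ be even with integral $1$, and let $\eps>0$. Expand
$u_n$ in Fourier series in $x$, drop the frequencies $|\xi|\leq R$, and convolve
the coefficient of frequency $\xi$ with $\eps|\xi|\rho(\eps\xi y)$. For
$R=R(\eps)$ large, this defines a solution $\tilde u_n$ for $y$ near
$\overline{I_2}$. The Fourier multiplier $\hat\rho(\eta/(\eps\xi))$ is homogeneous
of degree zero and smooth away from the origin, and the dropped part is smoothing.
Hence the defect measure of $(\tilde u_n)$ is
$|\hat\rho(\eta/(\eps\xi))|^2\mu$. Each Fourier coefficient of $\tilde u_n$,
multiplied by $e^{-it\xi^2}$, satisfies \eqref{eq:1d}. We sum over $\xi$, let
$n\to\infty$, then let $\eps\to0$. Since the multiplier tends to the characteristic
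function of $\{\eta=0\}$, the mass of $\mu^{\rm h}$ over $\{t\in T_1,\ y\in I_1\}$
is at most $\delta$ times its total mass. As $\delta$, $T_1$ and $I_1$ are
arbitrary, $\mu^{\rm h}=0$.
\end{proof}

\begin{prop}\label{prop:suff}
If $\omega$ meets every trap, then \eqref{eq:obs} holds for every $T>0$.
\end{prop}

\begin{proof}
Otherwise there are solutions $u_n(t)=e^{itA}u_n(0)$ with $\norm{u_n(0)}=1$ which
tend to zero in $L^2((0,T)\times\omega)$. By Holmgren's theorem on the connected
surface $S\setminus\Sigma$, they tend weakly to zero. Let $\mu$ be a defect measure
of $(u_n)$ on $S\setminus\Sigma$. By corollary~\ref{cor:nonconc}, no mass is lost
at $\Sigma$, so that $\mu\neq0$.

In a direction which is not periodic, at least one of the two half-geodesics
through a given point is infinite, and it meets $\omega$ by (V1). By invariance,
$\mu$ does not charge the set of these directions. Hence it charges one of the
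countably many periodic directions, which we take to be horizontal. By
corollary~\ref{cor:nonconc} again, $\mu$ has no mass over $G$. Therefore the set
$\mathcal U$ of the horizontal cylinders over which $\mu^{\rm h}\neq0$ is nonempty.
By lemma~\ref{lem:cyl}, no member of $\mathcal U$ meets $\omega$.

Let $C\in\mathcal U$ have a transparent end, say its bottom, on a leaf $L$. We
claim that another end on $L$ belongs to a member of $\mathcal U$. Since
$\Per(L)=\ell_C\Z$, the coordinates define a finite branched covering
\[
\pi:L_h\to(\R/\ell_C\Z)\times(-h,h)
\]
which is a local translation outside $\Sigma$. It maps the collar of this end of
$C$ one-to-one onto $\{y>0\}$. Let $\pi_*u_n$ be the sum of $u_n$ over the fibers
of $\pi$. For a test function $\varphi$ on the target, $\varphi\circ\pi$ belongs to
$D(A)$ and $A(\varphi\circ\pi)=-(\Delta\varphi)\circ\pi$. Hence $\pi_*u_n$ solves
the Schr\"odinger equation on the whole target cylinder, including across $y=0$.

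Assume that the claim fails. On $\{y<0\}$, $(\pi_*u_n)$ is locally a finite sum of
sequences whose measures have no horizontal part. By lemma~\ref{lem:cyl}, its
measure has no horizontal part anywhere. On the collar of $C$, $u_n$ is the
difference between $\pi_*u_n$ and the contributions of the other ends on $L$. Hence
$\mu^{\rm h}$ vanishes over this collar, and over $C$ by lemma~\ref{lem:cyl}. This
contradicts $C\in\mathcal U$ and proves the claim.

The member $C'$ of $\mathcal U$ given by the claim satisfies
$\ell_{C'}\in\Per(L)=\ell_C\Z$. Therefore the members of $\mathcal U$ of largest
circumference form a trap. This trap does not meet $\omega$, contrary to the
assumption.
\end{proof}

\section{The paraxial operator}\label{sec:par}

For $k_0\in\R$ and $\kappa>0$, we consider on $S$ the operator
\[
H_\kappa=-\partial_y^2+\kappa(D_x-k_0).
\]
It is the operator of the classical parabolic approximation for waves which travel
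almost horizontally. It is not elliptic, and we must rule out the existence of
several boundary conditions at $\Sigma$.

\begin{prop}\label{prop:esa}
The operator $H_\kappa$ is essentially self-adjoint on
$C_c^\infty(S\setminus\Sigma)$. Thus the domain of its closure consists of all
$a\in L^2(S)$ such that $H_\kappa a\in L^2(S)$ in the sense of distributions on
$S\setminus\Sigma$.
\end{prop}

To prove it, we dilate $x$ and $y$ and drop constants, so that the operator is
$D_x-\partial_y^2$ and (V2) holds with $c=2$. Fix $r\in(0,1)$ such that all saddle
connections and closed geodesics are longer than $100r$. For $\zeta\in\R$, let
$\eps(\zeta)$ be the largest $\eps\leq r$ such that the parallelogram
\[
\Pi_\zeta=\{0<x<\eps,\ |y-2\zeta x|<4r\}
\]
contains no holonomy of a saddle connection. It is positive, since the set of
holonomies is locally finite.

\begin{lem}\label{lem:count}
For every nonnegative $m\in L^1(\R)$,
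\[
\liminf_{\lambda\to\infty}\ \lambda^{-1/2}\int_\R\jb{\zeta/\lambda}^{-2}
\Big(\frac{m(\zeta)}{\eps(\zeta)}\Big)^{1/2}d\zeta=0 .
\]
\end{lem}

\begin{proof}
Let $v=(v_1,v_2)$ run over the holonomies with $0<v_1<r$ which are shortest in
their direction. Set $\sigma_v=|v_2|/v_1$ and
$I_v=\{\zeta\mid|v_2-2\zeta v_1|<4r\}$. This interval has length $4r/v_1$, and
$|\zeta|\asymp\sigma_v$ on it. If $\eps(\zeta)<r$, then $\eps(\zeta)=v_1$ for some
$v$ with $\zeta\in I_v$. We call $v$ \emph{exceptional} if $d_v=v_1|v_2|\leq1/2$.
Let $\mathcal X$ be the set of the $\zeta$ for which such a $v$ can be taken
exceptional.

If $v\neq v'$ and $\sigma_v\leq\sigma_{v'}$, then
$2\leq|v\wedge v'|\leq2v_1|v_2'|$. Hence the intervals
$[v_2^2,v_1^{-2}]=[\sigma_vd_v,\sigma_v/d_v]$ attached to exceptional vectors have
disjoint interiors. In particular, the corresponding sequences $\sigma_v$ and
$v_1^{-1}$ grow at least geometrically. We call $\lambda\geq2$ \emph{good} if it
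lies in none of the intervals $(\sigma_vd_v^{1/2},\sigma_v/d_v)$ with $v$
exceptional. On the logarithmic scale these are the last three quarters of the
previous intervals. The good set therefore has lower logarithmic density at least
$1/4$, so that
\begin{equation}\label{eq:good}
\int_{\rm good}\frac{d\lambda}{\lambda\ln\lambda}=\infty .
\end{equation}

The contribution of $\mathcal X$ to the integral is
$\lesssim\sum\jb{\sigma_v/\lambda}^{-2}v_1^{-1}\delta_v$, where the sum is over
exceptional vectors and $\delta_v=(\int_{I_v}m)^{1/2}$ tends to zero as
$\sigma_v\to\infty$. The terms with $v_1^{-2}\leq\lambda$ add up to
$o(\sqrt\lambda)$. If $\lambda$ is good, the other terms have
$\lambda\leq\sigma_vd_v^{1/2}$, i.e.\ $v_1^{-1}\leq\sigma_v^{3/2}/\lambda$. Each of
them is at most $\lambda\sigma_v^{-1/2}\delta_v$ with $\sigma_v\geq\lambda$, so
they also add up to $o(\sqrt\lambda)$.

Let $\Lambda\geq2$. A vector which is not exceptional and has
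$\sigma_v\lesssim\Lambda$ satisfies $v_1^2\gtrsim1/\Lambda$. By (V2), the slopes of
the vectors with $h\leq v_1\leq2h$ are $h^{-2}/2$ apart. Hence there are
$O(\Lambda h^2)$ such vectors in each of the $O(\ln\Lambda)$ relevant dyadic ranges
of $v_1$, and
\[
\int_{\{|\zeta|\leq\Lambda\}\setminus\mathcal X}\frac{d\zeta}{\eps(\zeta)}
\lesssim\Lambda+\sum v_1^{-2}\lesssim\Lambda\ln\Lambda .
\]
For $\Lambda=2,4,8,\dots$, let $m_\Lambda$ be the integral of $m$ over
$\{\Lambda/2\leq\jb\zeta<\Lambda\}$. By the Cauchy--Schwarz inequality, the
contribution of $\R\setminus\mathcal X$ is
$\lesssim(\lambda\ln\lambda)^{1/2}\gamma(\lambda)$, where
\[
\gamma(\lambda)=\sum_\Lambda\min(\Lambda/\lambda,\lambda/\Lambda)^{1/2}m_\Lambda^{1/2}.
\]
By Young's inequality, $\int\gamma(\lambda)^2d\lambda/\lambda<\infty$. In view of
\eqref{eq:good}, $\gamma(\lambda)^2\ln\lambda$ tends to zero along a sequence of
good $\lambda\to\infty$.
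\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:esa}]
We have to show that $a\in L^2(S)$ vanishes if
\begin{equation}\label{eq:def}
\partial_xa=i\partial_y^2a\pm a\quad\text{on }S\setminus\Sigma .
\end{equation}
Let $Y_s$ be the vertical flow. It is defined almost everywhere and preserves the
area. Let $\rho\in C_c^\infty(-1,1)$ have integral $1$, and set
$a^\lambda=\int\lambda\rho(\lambda s)\,a\circ Y_s\,ds$. Then $a^\lambda\to a$ in
$L^2$ as $\lambda\to\infty$. Cut $S$ along the vertical segments of length
$1/\lambda$ issuing from $\Sigma$. Outside these slits, $a^\lambda$ solves
\eqref{eq:def} and all its $y$-derivatives are in $L^2$. Hence it is smooth, up to
each side of the slits. A neighborhood of a cone point is a union of half-disks
$\{\pm x>0\}$. Integrating $\partial_x|a^\lambda|^2$ over the cut surface gives
\[
2\norm{a^\lambda}^2\leq\sum_{\text{half-disks}}
\int_{-1/\lambda}^{1/\lambda}|a^\lambda(0^\pm,y)|^2dy .
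\]
It is therefore enough to find a sequence $\lambda\to\infty$ along which all these
boundary values are uniformly $o(\sqrt\lambda)$.

Fix $\theta\in C_c^\infty(-r,r)$ equal to $1$ near $0$, and set
\[
a_{l,\zeta}=\int\theta^{(l)}(s)e^{-i\zeta s}\,a\circ Y_s\,ds,\qquad
m(\zeta)=\sum_{l=0}^3\norm{a_{l,\zeta}}^2 .
\]
By Plancherel's theorem in $s$, $m\in L^1(\R)$. We consider a half-disk $\{x>0\}$.
The half-disks $\{x<0\}$ are treated in the same way with $-\Pi_\zeta$, and with
the same functions $m$ and $\eps$.

By the definition of $\eps(\zeta)$, the geodesics issuing from the cone point into
this half-disk define a local translation $\iota:\Pi_\zeta\to S\setminus\Sigma$. It
is injective on
\[
\Pi'_\zeta=\{0<x<\eps(\zeta)/2,\ |y-2\zeta x|<r\}.
\]
Indeed, assume that $\iota(p)=\iota(p+v)$ with $p,p+v\in\Pi'_\zeta$, $v\neq0$ and
$v_1\geq0$. If $v_1=0$, we get a closed geodesic shorter than $2r$. If $v_1>0$,
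then $v\in\Pi_\zeta$, and the equality $\iota(tp)=\iota(tp+v)$ propagates to all
$t\in(0,1]$. Letting $t\to0$ gives $\iota(v)\in\Sigma$. Both cases are impossible.

We pull $a$ back by $\iota$ and test it against a wave packet which stays in
$\Pi_\zeta$:
\[
F_\zeta(x)=\int a(x,y)\,\theta(y-2\zeta x)\,e^{-i\zeta y+i\zeta^2x}\,dy .
\]
By \eqref{eq:def}, $F_\zeta'\mp F_\zeta$ is given by the same integral with
$i\theta''$ in place of $\theta$. Hence $|F_\zeta(x)|+|F_\zeta'(x)|$ is at most the
value of $2|a_{0,\zeta}|+|a_{2,\zeta}|$ at $(x,2\zeta x)$. Moreover
$\partial_y(e^{-i\zeta y}a_{l,\zeta})=-e^{-i\zeta y}a_{l+1,\zeta}$. The
one-dimensional Sobolev inequalities in $x$ and in $y$, and the injectivity of
$\iota$, yield
\[
|F_\zeta(0^+)|^2\lesssim\frac1{\eps(\zeta)}\int_0^{\eps(\zeta)/2}
\big(|F_\zeta|^2+|F_\zeta'|^2\big)dx
\lesssim\frac1{\eps(\zeta)}\sum_{l=0}^3\int_{\Pi'_\zeta}|a_{l,\zeta}|^2
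\leq\frac{m(\zeta)}{\eps(\zeta)} .
\]
By \eqref{eq:def}, the trace $a(0^+,\cdot)$ exists as a distribution, and
$\zeta\mapsto F_\zeta(0^+)$ is the Fourier transform of $\theta\,a(0^+,\cdot)$.
Therefore, for large $\lambda$ and $|y|\leq1/\lambda$,
\[
|a^\lambda(0^+,y)|\lesssim\int\jb{\zeta/\lambda}^{-2}|F_\zeta(0^+)|\,d\zeta ,
\]
and lemma~\ref{lem:count} provides the required sequence.
\end{proof}

From now on $H_\kappa$ denotes the self-adjoint closure. We set
$V=\{v\in H^1(S)\mid D_xv=k_0v\}$. For imaginary $\kappa$, the limit
$\kappa\to\infty$ is a large drift limit, in which energy estimates select first
integrals as in \cite{BHN}. The next proposition transfers this property to some
real $\kappa$ by analyticity.

\begin{prop}\label{prop:aver}
Let $\phi\in V$ and $E\in\R$ satisfy
$\scal{\partial_yv}{\partial_y\phi}=E\scal v\phi$ for all $v\in V$. For every
$\delta>0$ there is a $\kappa>0$ such that
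$\norm{\one_{|H_\kappa-E|>\delta}\phi}\leq\delta$.
\end{prop}

\begin{proof}
We assume $\norm\phi=1$ and set $D=D_x-k_0$ and $F_0=(E-i)^{-1}$. Let
$0<\eps\leq1$, and let $\kappa=|\kappa|e^{i\alpha}$ lie in the closed sector
$0\leq\alpha\leq\pi/4$. On $H^1(S)$, consider the form
\[
q(b,v)=\scal{\partial_yb}{\partial_yv}+\eps\scal{Db}{Dv}+\kappa\scal{Db}v-i\scal bv .
\]
It is a compact perturbation of a coercive form, and
\[
-\Im\big(e^{-i\alpha}q(b,b)\big)
=\sin\alpha\,\big(\norm{\partial_yb}^2+\eps\norm{Db}^2\big)+\cos\alpha\,\norm b^2 .
\]
Hence there is a unique $b\in H^1(S)$ such that $q(b,v)=\scal\phi v$ for all $v$.
It satisfies $\norm b\leq\sqrt2$ and $\sin\alpha\norm{\partial_yb}^2\leq\sqrt2$.
The function $F_\eps(\kappa)=\scal b\phi$ is holomorphic near the closed sector and
bounded by $\sqrt2$ on it.

Let $\kappa>0$ and $\eps\to0$. Any weak limit of $b$ solves
$(H_\kappa-i)b=\phi$ on $S\setminus\Sigma$. By proposition~\ref{prop:esa},
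$F_\eps(\kappa)$ tends to $F(\kappa)=\scal{(H_\kappa-i)^{-1}\phi}\phi$.

Now let $|\kappa|\to\infty$ with $\alpha>0$ fixed and $\eps$ arbitrary. Dividing
the equation by $\kappa$ shows that any weak limit of $b$ satisfies $Db=0$. Its
$y$-derivative is in $L^2$, so it belongs to $V$. The equation with $v=\phi$ reads
$\scal{\partial_yb}{\partial_y\phi}-i\scal b\phi=1$, which becomes
$(E-i)\scal b\phi=1$ in the limit. Thus $F_\eps(\kappa)\to F_0$ uniformly in
$\eps$.

Let $\nu$ be the harmonic measure of the sector seen from $e^{i\pi/8}$. For $R>0$
we have $F_\eps(Re^{i\pi/8})=\int F_\eps(R\kappa)\,d\nu(\kappa)$. Letting
$\eps\to0$, then $R\to\infty$, we obtain
\[
\int_0^\infty\big(F(R\kappa)-F_0\big)\,d\nu(\kappa)\to0 .
\]
The spectrum of the normal operator $(H_\kappa-i)^{-1}$ and the point $F_0$ lie on
the circle $|z-i/2|=1/2$. On this circle, $|z-F_0|^2$ coincides with a real linear
function of $z-F_0$. Hence
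\[
\int_0^\infty\norm{(H_{R\kappa}-i)^{-1}\phi-F_0\phi}^2\,d\nu(\kappa)\to0 .
\]
Since $\nu$ gives positive mass to $(0,\infty)$, the proposition follows from the
spectral theorem.
\end{proof}

\section{The transmutation of high frequency solutions into paraxial solutions}
\label{sec:trans}

In this section the horizontal direction is periodic, and $k_0\in\R$ and $\ell>0$
are fixed. We set $s_j=\xi_j-k_0$ and $\mathcal K=k_0+4\pi\Z/\ell$. Let
$\mathcal P$ be the finite set made of the circumferences of the horizontal
cylinders and of the abscissas of the cone points on their ends. Given
$k\in\mathcal K$ and a mode $j=(C,\xi_j)$, let $j'=(C,\xi_j+d_C)$, where $d_C$ is
the element of $2\pi\Z/\ell_C$ nearest to $k-k_0$.

The following lemma says that the phases gained by the modes $j'$ across the
cylinders can be made to imitate those of $H_\kappa$, for any prescribed $\kappa$.

\begin{lem}\label{lem:phase}
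For every $\kappa>0$ there is a sequence of $k\to+\infty$ in $\mathcal K$ along
which $e^{i(k-k_0)p}\to1$ for all $p\in\mathcal P$ and, for all $j$ with $s_j<0$,
\[
\exp\Big(iw_j\sqrt{k^2-\xi_{j'}^2}\Big)\to\exp\Big(iw_j\sqrt{\kappa|s_j|}\Big).
\]
\end{lem}

\begin{proof}
By Dirichlet's approximation theorem, there are $\alpha\in(0,1]$ and a sequence of
$q\to+\infty$ in $4\pi\Z/\ell$ such that $\dist(qp,2\pi\Z)\lesssim q^{-\alpha}$ for
all $p\in\mathcal P$. In particular $q+\eps_C\in2\pi\Z/\ell_C$ for some
$\eps_C=O(q^{-\alpha})$. We look for $k=k_0+nq$ with an integer $n\in[M,2M]$, where
$M=q^\beta$ and $\beta\in(0,\alpha/2)$ is chosen below. The first requirement then
holds uniformly in $n$, and $\xi_{j'}=k+s_j+n\eps_C$. For a fixed $j$ with $s_j<0$,
Taylor's formula gives, uniformly in $n$,
\[
\Theta_j(n):=w_j\sqrt{k^2-\xi_{j'}^2}
=w_j\sqrt{2nq(|s_j|-n\eps_C)}+o(1)=\sum_{r=0}^Rc_{j,r}n^{r+1/2}+o(1).
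\]
Here $R$ depends only on $\alpha$, the $c_{j,r}=O(\sqrt q)$ do not depend on $n$ or
$\beta$, and $c_{j,0}=w_j\sqrt{2q|s_j|}$.

For a finitely supported family of integers $\nu=(\nu_j)$, set
$\gamma_r=\sum_j\nu_jc_{j,r}$ and $\Theta(n)=\sum_r\gamma_rn^{r+1/2}$. By a
diagonal extraction, we assume that $\ln|\gamma_r|/\ln q$ has a limit
$t_r\in[-\infty,1/2]$ for all $\nu$ and $r$. We choose $\beta$ outside a countable
set so that, for each $\nu$, the finite numbers among the $t_r/\beta+r+1/2$ are
distinct and are not integers. Let $b(\nu)\in[-\infty,\infty)$ be the largest of
these numbers.

If $b(\nu)<0$, then $\Theta\to0$ uniformly on $[M,2M]$. If $b(\nu)>0$, let
$l=\lceil b(\nu)\rceil$. One term dominates in each derivative of $\Theta$. Thus
$\Theta^{(l)}$ is monotone on $[M,2M]$, varies there by a bounded factor, and has
size $M^{b(\nu)-l+o(1)}$ with $-1<b(\nu)-l<0$. The Kusmin--Landau inequality for
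$l=1$ and van der Corput's $l$-th derivative test for $l\geq2$ (cf.\ chapter~2 of
\cite{GK}) then give $\sum_ne^{i\Theta(n)}=o(M)$.

Consequently, the distribution of $(e^{i\Theta_j(n)})_j$ in the infinite torus, for
$n$ uniformly distributed in $[M,2M]$, converges to the Haar measure of the closed
subgroup annihilated by all $\nu$ with $b(\nu)<0$. Such a $\nu$ satisfies
$\sum_j\nu_jw_j\sqrt{|s_j|}=0$, since otherwise $t_0=1/2$. Hence the point
$(\exp(iw_j\sqrt{\kappa|s_j|}))_j$ lies in the support of the limit measure, and
suitable choices of $n$ converge to it.
\end{proof}

\begin{prop}\label{prop:trans}
For all large $k\in\mathcal K$, let $u^k$ be a finite sum of eigenfunctions of $A$
such that $\norm{u^k}+\norm{(A-k^2)u^k}\leq1$. For every $\kappa>0$, there are
$a\in D(H_\kappa)$ and a sequence of $k\to+\infty$ in $\mathcal K$ along which, for
all $j$,
\[
u^k_{j'}(0)\to a_j(0),\qquad u^k_{j'}(w_j)\to a_j(w_j).
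\]
Moreover $\norm a+\norm{H_\kappa a}\leq K$, where $K$ does not depend on $\kappa$.
\end{prop}

\begin{proof}
We take the sequence of lemma~\ref{lem:phase}, along which $\xi_{j'}-k\to s_j$, and
we apply the notation $g$, $h$, $b$ of section~\ref{sec:res} to $u^k$. By
theorem~\ref{th:adm} and \eqref{eq:m1}, after extraction, the limits
\[
\hat g_j^\pm=\lim g_{j'}^\pm,\qquad\hat h_j^\pm=\lim\,(2k)^{-1/2}h_{j'}^\pm,\qquad
\hat b_j=\lim b_{j'}
\]
exist for all $j$. They satisfy $\sum_j\hat b_j^2\lesssim1$,
$|\hat g_j^\pm|\leq\hat b_j$ and $|\hat h_j^\pm|\lesssim|s_j|^{1/2}\hat b_j$.

On an edge, with $x$ measured from its origin, the first property in
lemma~\ref{lem:phase} gives $e^{-i(k-k_0)x}e_{j'}\to e_j$. We pass to the limit in
the two expansions of $e^{-i(k-k_0)x}g$ and of $(2k)^{-1/2}e^{-i(k-k_0)x}h$ against
a test function, using \eqref{eq:m1} for dominated convergence. This yields, as
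distributions on each open edge,
\begin{equation}\label{eq:match}
\sum_{\rm above}\hat g_j^+e_j=\sum_{\rm below}\hat g_j^-e_j,\qquad
\sum_{\rm above}\hat h_j^+e_j=\sum_{\rm below}\hat h_j^-e_j ,
\end{equation}
where the sums run over the modes of the cylinders above and below the edge.

We now construct functions $a_j$ on $[0,w_j]$ such that
\begin{equation}\label{eq:cauchy}
a_j(0)=\hat g_j^+,\quad a_j'(0)=\sqrt\kappa\,\hat h_j^+,\qquad
a_j(w_j)=\hat g_j^-,\quad a_j'(w_j)=\sqrt\kappa\,\hat h_j^- .
\end{equation}
Assume first that $s_j<0$, and set
$\eta_j=(k^2-\xi_{j'}^2)^{1/2}\sim\sqrt{2k|s_j|}$. Up to an error $O(1/\eta_j)$,
the vector $(g_{j'}^-,h_{j'}^-/\eta_j)$ is obtained from
$(g_{j'}^+,h_{j'}^+/\eta_j)$ by a rotation of angle $w_j\eta_j$. This angle tends
to $w_j\sqrt{\kappa|s_j|}$ modulo $2\pi$. Hence the solution of
$-a_j''+\kappa s_ja_j=0$ with the data \eqref{eq:cauchy} at $0$ also has the data
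\eqref{eq:cauchy} at $w_j$.

Assume now that $s_j\geq0$. Then $\hat h_j^\pm=\mp\sqrt{s_j}\,\hat g_j^\pm$, by
\eqref{eq:m3} if $s_j>0$ and because both sides vanish if $s_j=0$. We fix a smooth
cutoff $\theta$ equal to $1$ near $0$ and to $0$ beyond $\min w_C/2$, and take
\[
a_j(y)=\hat g_j^+\,\theta(y)e^{-\sqrt{\kappa s_j}\,y}
+\hat g_j^-\,\theta(w_j-y)e^{-\sqrt{\kappa s_j}\,(w_j-y)} .
\]

In both cases, $a_j$ and $-a_j''+\kappa s_ja_j$ are $O(\hat b_j)$ uniformly in $y$
and $\kappa$. Thus $a=\sum_ja_je_j$ and the function $H_\kappa a$ computed in the
open cylinders are bounded in $L^2(S)$ uniformly in $\kappa$. By \eqref{eq:match}
and \eqref{eq:cauchy}, neither $a$ nor $\partial_ya$ jumps across the open edges.
Hence this function is $H_\kappa a$ on $S\setminus\Sigma$, and $a\in D(H_\kappa)$
by proposition~\ref{prop:esa}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{th:trapped}]
Consider the graph whose edges are the members of $\mathcal T$. A transparent end
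is attached to a vertex which represents its leaf, and all the opaque ends are
attached to one extra vertex. By definition~\ref{def:trap}, only the extra vertex
can have degree one. Hence the graph contains a simple cycle, possibly a loop. Let
$c_C=1$ or $-1$ if this cycle crosses $C$ upwards or downwards, and $c_C=0$
otherwise.

If the cycle avoids the extra vertex, we take $k_0=0$. Otherwise we take
$k_0=2\pi/\ell$, and we choose the origins of $x$ in the successive cylinders so
that their coordinates agree modulo $\ell$ on the leaves which join them. By (V1)
the members of $\mathcal T$ have commensurable heights, so we can choose $\eta>0$
such that $\eta w_C\in2\pi\Z$ for all $C\in\mathcal T$. If $\mathcal T$ is a single
cylinder with two opaque ends, we also allow $\eta=\pi/w_C$.

For $k\in2\pi\Z/\ell$, let $\phi_k$ be given by \eqref{eq:phik} and set
\[
\mathcal B_k(u)=\eta\sum_{C\in\mathcal T}c_C
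\big(\cos(\eta w_C)\,u_{(C,k)}(w_C)-u_{(C,k)}(0)\big).
\]
Integrating by parts in $y$ gives, for $u\in D(A)$, $a\in D(H_\kappa)$ and
$v\in V$,
\begin{gather}
\scal{(A-k^2-\eta^2)u}{\phi_k}=\mathcal B_k(u),\qquad
\scal{(H_\kappa-\eta^2)a}{\phi_{k_0}}=\mathcal B_{k_0}(a),\label{eq:green}\\
\scal{\partial_yv}{\partial_y\phi_{k_0}}-\eta^2\scal v{\phi_{k_0}}
=\mathcal B_{k_0}(v).\notag
\end{gather}
The trace of $v\in V$ is a multiple of $e^{ik_0x}$ on each end, hence it is
continuous on $G$. If $k_0=0$, it is constant on each leaf. If $k_0=2\pi/\ell$, it
is a constant multiple of $e^{ik_0x}$ on the leaf of a transparent end of a member
of $\mathcal T$. It vanishes on the leaf of an opaque end, since this leaf has a
period outside $\ell\Z$. In all cases the terms of $\mathcal B_{k_0}(v)$ cancel
along the cycle. Therefore $\phi_{k_0}\in V$ satisfies the assumption of
proposition~\ref{prop:aver} with $E=\eta^2$.

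Set $E_k=k^2+\eta^2$. By the spectral theorem and a diagonal argument, it is enough
to prove that, for every $\delta>0$, there are arbitrarily large $k\in\mathcal K$
such that $\norm{\one_{|A-E_k|>\delta}\phi_k}\leq\delta$. Assume that this fails
for some $\delta$. For all large $k\in\mathcal K$, the function
$u=(A-E_k)^{-1}\one_{|A-E_k|>\delta}\phi_k$ then satisfies
$\mathcal B_k(u)\geq\delta^2$ by \eqref{eq:green}, and
$\norm u+\norm{(A-k^2)u}$ is bounded. Truncating its eigenfunction expansion and
rescaling, we obtain functions $u^k$ as in proposition~\ref{prop:trans} with
$|\mathcal B_k(u^k)|\geq c>0$.

For $C\in\mathcal T$ and $j=(C,k_0)$, we have $j'=(C,k)$.
Proposition~\ref{prop:trans} and \eqref{eq:green} therefore give, for \emph{every}
$\kappa>0$, a function $a$ such that, for all $\delta'>0$,
\[
c\leq|\scal{(H_\kappa-\eta^2)a}{\phi_{k_0}}|
\leq K\delta'\norm{\phi_{k_0}}
+K(1+\eta^2)\norm{\one_{|H_\kappa-\eta^2|>\delta'}\phi_{k_0}} .
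\]
For small $\delta'$ this contradicts proposition~\ref{prop:aver}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{th:main}]
The equivalence of i) and iii) is theorem~5.1 in \cite{Mil}, and ii) obviously
implies i). By proposition~\ref{prop:suff}, iv) implies ii). If $\omega$ does not
meet some trap, the functions $\phi_k$ of theorem~\ref{th:trapped} vanish on
$\omega$ and have a constant nonzero norm. They violate \eqref{eq:obs} for every
$T$. Thus i) implies iv).
\end{proof}

\section{Application to polygons}\label{sec:poly}

Let $P$ be a polygon with angles in $\pi\Q$, and let $\Gamma$ be the finite group
generated by the linear parts of the reflections in its sides. The unfolding $S$ is
glued from the copies $\gamma P$, $\gamma\in\Gamma$. The group $\Gamma$ acts on $S$
by isometries with quotient $P$. The Dirichlet Laplacian of $P$ is the restriction
of $A$ to the \emph{odd} functions, i.e.\ those with
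$u\circ\gamma=(\det\gamma)u$ for all $\gamma\in\Gamma$. Points of $S$ above the
vertices where the total angle is $2\pi$ are not counted in $\Sigma$.

\begin{prop}\label{prop:poly}
Assume that $S$ is a lattice surface of genus at least two and that each of its
cylinders is a trap by itself. Then the conclusion of theorem~\ref{th:poly} holds
for $P$.
\end{prop}

\begin{proof}
Let $\tilde\omega$ be the preimage of $\omega$ in $S$. If $\omega$ meets every
band, then $\tilde\omega$ meets every cylinder, and we apply
proposition~\ref{prop:suff} to odd functions.

Otherwise $\tilde\omega$ misses a cylinder $C=(\R/\ell\Z)\times(0,w)$, which we
take to be horizontal. Let $\phi_k$, $k\in\mathcal K$, be given by the proof of
theorem~\ref{th:trapped} for the trap $\{C\}$. The odd functions
$\psi_k=\sum_\gamma(\det\gamma)\,\phi_k\circ\gamma$ vanish on $\tilde\omega$ and
satisfy the conclusion of this theorem. They violate \eqref{eq:obs}, provided that
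$\norm{\psi_k}\gtrsim1$. We have
\[
\norm{\psi_k}^2=|\Gamma|\sum_\gamma(\det\gamma)\scal{\phi_k\circ\gamma}{\phi_k}.
\]
By the Riemann--Lebesgue lemma, the terms for which $\gamma$ does not fix the
vector $(1,0)$ tend to zero. Besides the identity, at most one reflection $\sigma$
fixes this vector, and its term vanishes unless $\sigma C=C$. In that case
$\sigma(x,y)=(x+p,w-y)$ on $C$, with $2p\in\ell\Z$. Hence
$e^{ikp}=e^{ik_0p}=\pm1$ for all $k\in\mathcal K$. If this sign is $+$, we take
$\eta=2\pi/w$. If it is $-$, then $k_0\neq0$, so both ends of $C$ are opaque and we
may take $\eta=\pi/w$. In both cases $\phi_k\circ\sigma=-\phi_k$, and the term of
$\sigma$ is positive.
\end{proof}

\begin{lem}\label{lem:reg}
On the unfolding of the regular $n$-gon with $n=5$ or $n\geq7$, every end of every
cylinder is opaque.
\end{lem}

\begin{proof}
Center $P$ at the origin. Let $X$ be the translation surface obtained by gluing
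each side $e$ of $P$ to the side $-e$ of a copy of $-P$. Since
$\gamma P=(\det\gamma)P$ for all $\gamma\in\Gamma$, there is a branched translation
covering $S\to X$. As $n\geq5$, the cone points of both surfaces are exactly the
points which come from the vertices of $P$. Hence, in a periodic direction, which
we take to be horizontal, cylinders cover cylinders and leaves cover leaves. The
involution of $X$ which exchanges $P$ and $-P$ by $z\mapsto-z$ reverses each side.
It therefore acts transitively on the cone points of $X$, and so on its leaves.

Assume that an end on a leaf $L$ of $S$ is transparent. The cylinders with an end
on $L$ then have commensurable circumferences. The same holds for the image of $L$
in $X$, hence for every leaf of $X$. By connectedness, all the horizontal cylinders
of $X$, and of $S$, have commensurable circumferences. By (V1), their heights are
commensurable too. The vertical components $y_1,\dots,y_n$ of the successive sides
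of $P$ are integer combinations of these heights. They are not all zero, and they
satisfy $y_{l-1}+y_{l+1}=2\cos(2\pi/n)\,y_l$ cyclically. Hence $\cos(2\pi/n)$ is
rational, which forces $n\in\{3,4,6\}$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{th:poly}]
The unfolding of a regular polygon is a lattice surface by \cite{V92}. For $n=5$ or
$n\geq7$, each of its cylinders is a trap by lemma~\ref{lem:reg}. If a lattice
surface has exactly one cone point, there is only one leaf in each periodic
direction, so again each cylinder is a trap. Proposition~\ref{prop:poly} applies in
both cases. The L-shaped union of three equal squares belongs to the second case.
Its unfolding is square-tiled, hence a lattice surface (cf.~\cite{GJ}), and its
only cone point lies above the re-entrant corner.
\end{proof}

\end{document}
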